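\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,bm,mathrsfs}
\usepackage{enumitem}
\setenumerate{label={\rm (\alph{*})}}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\operatorname{BD}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\ld}{\operatorname{LD}}
\newcommand{\sobo}{\operatorname{W}}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\ball}{\operatorname{B}}
\newcommand{\locc}{\mathrm{loc}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\di}{\operatorname{div}}
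\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dista}{\operatorname{dist}}
\newcommand{\sg}{\bm{\varepsilon}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Ea}{\mathscr{E}}
\newcommand{\Ln}{\mathscr{L}^{n}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\rsym}{\R_{\mathrm{sym}}^{n\times n}}
\newcommand{\rdev}{\R_{\mathrm{dev}}^{n\times n}}
\newcommand{\be}{\mathbf{e}}

\begin{document}
\title[Bounded variation of minimisers on BD]{Bounded Variation of Minimisers for Convex Functionals on BD and in Hencky Plasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all minimisers of a large class of convex, linear growth functionals of the symmetric gradient belong to BV up to the boundary, and obey a Korn inequality in $\lebe^{1}$. No ellipticity in the radial direction is required for large strains, and the minimisers may have jump and Cantor parts. In particular, the displacements in Hencky's model of perfect plasticity with the von Mises yield criterion have bounded variation in every dimension. The same holds for all smooth, positively curved yield surfaces, and it can fail if the yield surface has a vertex.
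\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq 2$ and let $\Omega\subset\R^{n}$ be a bounded, connected, open set with Lipschitz boundary. We are concerned with the minimisers of
\begin{align}\label{eq:main}
\mathfrak{F}[u]:=\int_{\Omega}f(\sg(u))\dif x,\qquad u\colon\Omega\to\R^{n},
\end{align}
where $\sg(u):=\frac12(\D u+\D u^{\mathsf{T}})$ and $f$ is convex. The integrand is either of \emph{linear growth},
\begin{align}\label{eq:lg}
c_{0}|\xi|-c_{2}\leq f(\xi)\leq c_{1}(1+|\xi|)\qquad\text{for all }\xi\in\rsym
\end{align}
with $c_{0},c_{1}>0$ and $c_{2}\in\R$, or it is the energy density of Hencky plasticity, which grows linearly in the trace-free part of $\xi$.

By \emph{Ornstein's Non-Inequality} \cite{Ornstein,CFM}, the $\lebe^{1}$-norm of $\sg(u)$ does not control that of $\D u$. Minimisers are therefore sought in the space $\bd(\Omega)$ of integrable maps whose distributional symmetric gradient $\E u$ is a finite measure. This space was introduced for the needs of perfect plasticity \cite{Suquet,ST,Temam}, and it is strictly larger than $\bv(\Omega;\R^{n})$. The leading question of \textsc{Gmeineder \& Kristensen} \cite{GK} is under which conditions on $f$ the minimisers nevertheless belong to $\bv$ or to a Sobolev space.

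The answers given in \cite{GK} and its sequels first show that $\E u$ is a function with some higher integrability, and then apply Korn's inequality. This route is closed as soon as minimisers can jump, as they do in plasticity. We show here that the full gradient is a finite measure for a different reason. Minimality forces the \emph{direction} of $\E u$ to be regular, and this suffices for Korn's inequality in $\lebe^{1}$, however singular the measure $|\E u|$ may be.

\subsection{Generalised and Local Minimisers}
For $u\in\bd(\Omega)$, let $\E u=\Ea u\,\Ln+\E^{s}u$ be the Lebesgue decomposition of $\E u$. With the recession function $f^{\infty}(\xi):=\lim_{t\searrow0}tf(\xi/t)$, we define the measure
\begin{align*}
f[\E u]:=f(\Ea u)\Ln+f^{\infty}[\E^{s}u],\qquad f^{\infty}[\E^{s}u]:=f^{\infty}\Big(\frac{\dif\E^{s}u}{\dif|\E^{s}u|}\Big)|\E^{s}u|.
\end{align*}
Given a body force $F\in\sobo^{2,\infty}(\Omega;\R^{n})$, we call $u\in\bd(\Omega)$ a \emph{local minimiser} if $f[\E u](\Omega)<\infty$ and
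\begin{align}\label{eq:locmin}
f[\E u](\Omega)\leq f[\E(u+\varphi)](\Omega)-\int_{\Omega}\langle F,\varphi\rangle\dif x
\end{align}
for all $\varphi\in\bd(\Omega)$ with compact support in $\Omega$. The \emph{generalised minimisers} of \cite{GK} for a Dirichlet datum $u_{0}$ are the minimisers over $\bd(\Omega)$ of
\begin{align*}
\overline{\mathfrak{F}}_{u_{0}}[u]:=f[\E u](\Omega)+\int_{\partial\Omega}f^{\infty}\big((u_{0}-u)\odot\nu_{\partial\Omega}\big)\dif\mathcal{H}^{n-1}.
\end{align*}
They are local minimisers with $F=0$. Solutions of the relaxed traction and mixed problems are local minimisers as well. Minimisers need not be unique, and our results apply to all of them.

\subsection{Tangentially Elliptic and Hencky Integrands}
For $a>0$, let $H_{a}(\xi):=|\xi|^{2}/(2a)$ if $|\xi|<a$ and $H_{a}(\xi):=|\xi|-a/2$ if $|\xi|\geq a$. We also put $H_{0}(\xi):=|\xi|$.

\begin{definition}[Tangential ellipticity]\label{def:tang}
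A convex function $f\colon\rsym\to\R$ with \eqref{eq:lg} is called \emph{tangentially elliptic} if there are $a\geq0$ and $\ell,\Lambda>0$ such that
\begin{align}
&f-\ell H_{a}\ \text{is convex},\label{eq:T1}\\
&f\in\hold_{\locc}^{1,1}(\rsym\setminus\{0\})\quad\text{and}\quad|f''(\xi)|\leq\Lambda/|\xi|\ \text{ for a.e. }\xi.\label{eq:T2}
\end{align}
\end{definition}

For $|\xi|>a$, condition \eqref{eq:T1} reads $\langle f''(\xi)\zeta,\zeta\rangle\geq\ell|\zeta^{\perp}|^{2}/|\xi|$, where $\zeta^{\perp}$ is the component of $\zeta$ orthogonal to $\xi$. Thus $f$ may be affine along rays. The definition covers every radial integrand $f=g(|\cdot|)$ of linear growth for which $g\in\hold^{2}([0,\infty))$ is convex and non-decreasing, $tg''(t)$ is bounded, and $g'(0)>0$ or $g''(0)>0$. Examples are the total deformation $|\xi|$, the area integrand $\sqrt{1+|\xi|^{2}}$, and the model integrands of \cite{GK},
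\begin{align*}
\varphi_{\mu}(\xi):=\int_{0}^{|\xi|}\int_{0}^{s}(1+t^{2})^{-\frac{\mu}{2}}\dif t\dif s,\qquad\text{for \emph{every} }\mu>1.
\end{align*}

Let $\rdev$ denote the trace-free symmetric matrices and $\xi^{D}$ the trace-free part of $\xi$. Let $K\subset\rdev$ be compact and convex with $0$ in its relative interior. Let $\A$ be a symmetric linear map on $\rsym$ which is either positive definite or zero. The associated \emph{Hencky integrand} is
\begin{align}\label{eq:hencky}
f(\xi):=\sup\big\{\langle\sigma,\xi\rangle-\tfrac12\langle\A\sigma,\sigma\rangle\colon\ \sigma\in\rsym,\ \sigma^{D}\in K\big\}.
\end{align}
For positive definite $\A$, this is the energy density of an elastic, perfectly plastic body with compliance tensor $\A$ and yield surface $\partial K$; see \cite{AG,Temam,FS} for the existence theory. In this case $1+f(\xi)$ is comparable to $1+|\xi^{D}|+|\tr\xi|^{2}$, so that finite energy means $\di u\in\lebe^{2}(\Omega)$. The choice $\A=0$ gives the rigid-plastic material of limit analysis, for which finite energy means $\di u=0$.

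We say that $\partial K$ is \emph{positively curved} if it is a $\hold^{2}$-hypersurface in $\rdev$ with positive definite second fundamental form. This includes the criteria of von Mises, where $K$ is a ball, and of Hill, where $K$ is an ellipsoid.

\subsection{Background and Main Results}
\subsubsection{Contextualisation}
Recall that $f\in\hold^{2}(\rsym)$ is \emph{$\mu$-elliptic} if the eigenvalues of $f''(\xi)$ lie between positive multiples of $(1+|\xi|)^{-\mu}$ and $(1+|\xi|)^{-1}$. For such integrands, generalised minimisers belong to $\sobo_{\locc}^{1,1}$ if $\mu<1+\frac1n$ by \cite{GK}, and if $\mu<1+\frac2n$ by \textsc{Gmeineder} \cite{Gm20}. \textsc{Beck, Eitler \& Gmeineder} \cite{BEG} reached $\mu\leq3$ for locally bounded minimisers. Sobolev regularity cannot be expected beyond this value: for each $\mu>3$, \textsc{Gmeineder} \cite{Gm26} recently constructed an autonomous, scalar, $\mu$-elliptic problem with a minimiser that jumps.

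In Hencky plasticity, the central regularity theorem concerns the stress, which belongs to $\sobo_{\locc}^{1,2}$ by the work of \textsc{Seregin} \cite{Seregin,FS} and \textsc{Bensoussan \& Frehse} \cite{BF}. For evolution problems and more general yield surfaces, see \cite{Demyanov,BGM}. For the displacement, there are results on partial regularity \cite{FS} and on improved integrability \cite{BuF}. We know of no earlier result which shows that its gradient is a measure in the plastic zone.

Some subclasses of $\bd$ are known to lie in $\bv$. The results of \cite{CFI,Friedrich} require that there is no Cantor part and that the jump set has finite measure. Both properties can fail for minimisers. Closer to the present work is the description by \textsc{De Philippis \& Rindler} \cite{DPR} of the maps for which $\E u$ is a \emph{constant} matrix times a measure.

\subsubsection{Integrands of linear growth}
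We denote by $\mathcal{R}$ the space of rigid deformations $x\mapsto Ax+b$ with $A^{\mathsf{T}}=-A$.

\begin{theorem}\label{thm:linear}
Let $f$ be tangentially elliptic and $F\in\sobo^{2,\infty}(\Omega;\R^{n})$. Then every local minimiser $u\in\bd(\Omega)$, and in particular every generalised minimiser, belongs to $\bv(\Omega;\R^{n})$. Moreover,
\begin{align}\label{eq:estlinear}
\inf_{R\in\mathcal{R}}|\D(u-R)|(\Omega)\leq C\big(1+|\E u|(\Omega)\big),
\end{align}
where $C$ depends only on $f$, $\Omega$ and $\|F\|_{\sobo^{2,\infty}}$.
\end{theorem}

The estimate holds up to the boundary, although nothing is assumed about the boundary data. No boundedness of $u$ is required either.

\subsubsection{Perfect plasticity}
Our second result concerns the problem from which $\bd$ originates.

\begin{theorem}\label{thm:hencky}
Let $f$ be a Hencky integrand \eqref{eq:hencky} with positively curved yield surface, and let $F\in\sobo^{2,\infty}(\Omega;\R^{n})$. Then every local minimiser $u\in\bd(\Omega)$ belongs to $\bv(\Omega;\R^{n})$. Moreover,
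\begin{align}\label{eq:esthencky}
\inf_{R\in\mathcal{R}}|\D(u-R)|(\Omega)\leq C\Big(1+|\E u|(\Omega)+\int_{\Omega}|\di u|^{2}\dif x\Big),
\end{align}
where $C$ depends only on $K$, $\A$, $\Omega$ and $\|F\|_{\sobo^{2,\infty}}$.
\end{theorem}

Once $u\in\bv$ is known, \textsc{Alberti}'s theorem \cite{Alberti} asserts that $\dif\D^{s}u/\dif|\D^{s}u|$ has rank one. Since $|b\otimes b'|\leq\sqrt2\,|b\odot b'|$ for $b,b'\in\R^{n}$, we obtain

\begin{corollary}\label{cor:W11}
In Theorems~\ref{thm:linear} and \ref{thm:hencky} we have $|\D^{s}u|\leq\sqrt2\,|\E^{s}u|$. In particular, $u\in\sobo^{1,1}(\Omega;\R^{n})$ whenever $\E^{s}u=0$.
\end{corollary}

For the integrands $\varphi_{\mu}$, the interior $\sobo^{1,1}$-regularity from \cite{GK,Gm20,BEG} therefore extends to all of $\Omega$.

\subsubsection{The role of curvature}
The space $\bv$ in Theorems~\ref{thm:linear} and \ref{thm:hencky} cannot be replaced by $\sobo^{1,1}$ or $\operatorname{SBV}$, see Remark~\ref{rem:optimal}. Nor can the curvature hypotheses be dropped. For $\vartheta>0$, consider the cone
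\begin{align*}
\Gamma_{\vartheta}:=\{t\xi\colon\ t\geq0,\ \xi\in\rdev,\ |\xi-\be_{1}\odot\be_{2}|\leq\vartheta\}.
\end{align*}

\begin{theorem}\label{thm:counter}
For every $\vartheta>0$ there is a continuous map $u\in\bd(\Omega)\setminus\bv_{\locc}(\Omega;\R^{n})$ with the following properties, where $F=0$.
\begin{enumerate}
\item Let $f$ be convex with \eqref{eq:lg}, and let $f\geq\langle\sigma_{*},\cdot\rangle$ with equality on $\Gamma_{\vartheta}$ for some $\sigma_{*}\in\rsym$. Then $u$ is a generalised minimiser for its own boundary values.
\item Let $f$ be a Hencky integrand such that the normal cone of $K$ at some $\sigma_{*}\in\partial K$ contains $\Gamma_{\vartheta}$. Then $x\mapsto u(x)+(\A\sigma_{*})x$ is a local minimiser.
\end{enumerate}
\end{theorem}

Part (a) applies to smooth norms whose unit sphere has an arbitrarily small flat piece around the direction $\be_{1}\odot\be_{2}$. Such norms satisfy \eqref{eq:T2}. Part (b) applies to sets $K$ arbitrarily close to the von Mises ball in the Hausdorff distance.

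\subsubsection{Strategy of proof}
We write $\E u=P\lambda+e\Ln$ with a measure $\lambda\geq0$, a direction field $P$ and an elastic part $e\in\sobo_{\locc}^{1,2}$. The classical estimate for the stress formally contains the term $\int|\nabla P|^{2}\dif\lambda$. We prove a finite difference version of this bound directly for an arbitrary minimiser (Proposition~\ref{prop:direction}).

The main new ingredient is Theorem~\ref{thm:korn}, by which such a bound implies $u\in\bv$. Consider the rotation $\omega$ of $u$ in a coordinate plane. Where the restriction of $P$ to this plane is indefinite, with determinant $-\delta^{2}$, the compatibility conditions form a hyperbolic system with Riemann invariants $\omega\pm\delta\lambda$. This structure is familiar from slip-line theory \cite{Hill}; see \cite{BaFr} for a rigorous use of characteristics in a scalar model. It allows us to \emph{truncate} the rotation, and hence to pass from weak to strong type estimates in the manner of \textsc{Maz'ya} \cite{Mazya}. The truncation degenerates where the restriction of $P$ is almost semidefinite, but there the weak type estimate holds with a small constant.

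\subsection{Organisation of the Paper}
Section~\ref{sec:setup} contains notation and three auxiliary lemmas. The Korn inequality is established in Section~\ref{sec:korn}. In Section~\ref{sec:main} we estimate the direction of the strain and prove Theorems~\ref{thm:linear}, \ref{thm:hencky} and \ref{thm:counter}. The auxiliary lemmas are proved in the appendix, Section~\ref{sec:appendix}.

\section{Setup}\label{sec:setup}
\subsection{General Notation}
We write $\ball(x,r)$ for open balls, $\ball_{r}:=\ball(0,r)$, and $|U|$ for the Lebesgue measure of a set $U$. For a cube or ball $U$, the set $cU$ is its concentric dilate. Vectors and matrices carry the euclidean inner product $\langle\cdot,\cdot\rangle$. The standard basis of $\R^{n}$ is $\be_{1},\dots,\be_{n}$, the unit matrix is $I$, and $b\odot b':=\frac12(b\otimes b'+b'\otimes b)$. The divergence of a matrix field is taken row-wise. Throughout,
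\begin{align*}
q:=\frac{n}{n-1}\in(1,2].
\end{align*}
We fix a standard mollifier $\phi\geq0$ supported in $\ball_{1}$ and put $\phi_{s}:=s^{-n}\phi(\cdot/s)$. The notation $X\lesssim Y$ means $X\leq CY$. The constant $C$ depends only on $n$ unless stated otherwise.

\subsection{Functions of Bounded Deformation}
If $U$ is a ball or a cube and $u\in\bd(U)$, then there is $R\in\mathcal{R}$ with
\begin{align}\label{eq:poincare}
\|u-R\|_{\lebe^{q}(U)}\lesssim|\E u|(U),
\end{align}
see \cite{ST,Temam}. For $\xi\in\rsym$ we denote by $\xi'$ its upper left $2\times2$ block, and we put
\begin{align*}
\omega(v):=\tfrac12(\partial_{2}v_{1}-\partial_{1}v_{2}).
\end{align*}
Direct differentiation gives the compatibility conditions
\begin{align}\label{eq:compat}
\partial_{k}\omega(v)=\partial_{2}\sg(v)_{1k}-\partial_{1}\sg(v)_{2k},\qquad k=1,\dots,n.
\end{align}

We also use two classical facts on a ball $\ball$, for $1<p<\infty$; see \cite[Chpt.~III]{Galdi}. By \emph{Bogovski\u{\i}'s theorem}, every compactly supported $g\in\lebe^{p}(\ball)$ with mean zero is the divergence of a compactly supported $w\in\sobo^{1,p}(\ball;\R^{n})$. By the \emph{theorems of de Rham and Ne\v{c}as}, every $G\in\sobo^{-1,p}(\ball;\R^{n})$ which annihilates the solenoidal test fields equals $\nabla\pi$ for some $\pi\in\lebe^{p}(\ball)$ with mean zero, and $\|\pi\|_{\lebe^{p}}\leq C(p,\ball)\|G\|_{\sobo^{-1,p}}$.

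\subsection{Convex Analysis}\label{sec:convex}
We treat the following three cases together:
\begin{itemize}
\item[(L)] $f$ is tangentially elliptic;
\item[(H)] $f$ is a Hencky integrand, $\partial K$ is positively curved and $\A$ is positive definite;
\item[(R)] $f$ is a Hencky integrand, $\partial K$ is positively curved and $\A=0$.
\end{itemize}
Let $X:=\rsym$ in case (L) and $X:=\rdev$ otherwise, and let $\sigma^{X}$ be the orthogonal projection of $\sigma$ onto $X$. We denote by $f^{*}$ the polar function of $f$. In all cases, $\sigma^{X}$ is bounded on $\{f^{*}<\infty\}$. In cases (H) and (R), we have $f^{*}(\sigma)=\frac12\langle\A\sigma,\sigma\rangle$ if $\sigma^{D}\in K$, and $f^{*}(\sigma)=\infty$ otherwise. Moreover, $f^{\infty}$ is then the support function of $K$ on $\rdev$ and is infinite elsewhere. In case (H), $f$ is of class $\hold^{1}$.

We split each $\xi$ with $f(\xi)<\infty$ as
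\begin{align*}
\xi=\mathsf{m}(\xi)\mathsf{P}(\xi)+\mathsf{e}(\xi),\qquad\mathsf{m}(\xi)\geq0,\quad|\mathsf{P}(\xi)|\leq1.
\end{align*}
Here $\mathsf{e}(\xi):=\A f'(\xi)$ in case (H) and $\mathsf{e}(\xi):=0$ otherwise. We take $\mathsf{m}(\xi):=\max\{a,|\xi|\}$ in case (L) and $\mathsf{m}(\xi):=|\xi-\mathsf{e}(\xi)|$ otherwise, and we put $\mathsf{P}(\xi):=0$ if $\mathsf{m}(\xi)=0$. In case (H), the matrix $\xi-\mathsf{e}(\xi)$ is normal to $K+\R I$ and hence trace-free. As $f'(\xi)^{D}$ is bounded and $\langle\A I,I\rangle>0$, it follows that
\begin{align}\label{eq:ebound}
\tr\mathsf{e}(\xi)=\tr\xi,\qquad|\mathsf{e}(\xi)|\leq C(f)(1+|\tr\xi|)\qquad\text{in case (H)}.
\end{align}

Next, to each pair $(\zeta,\sigma)$ with $\sigma\in\partial f(\zeta)$ we assign a direction $\mathsf{N}=\mathsf{N}(\zeta,\sigma)$ with $|\mathsf{N}|\leq1$. In cases (H) and (R), let $\mathsf{N}:=\mathbf{n}(\sigma^{D})$, where $\mathbf{n}$ is a Lipschitz extension to $K$ of the outer unit normal of $\partial K$ with $|\mathbf{n}|\leq1$. In case (L), put $f_{1}:=f-\ell H_{a}$. By the sum rule for subdifferentials, we may require that
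\begin{align}\label{eq:Ndef}
\mathsf{N}\in\partial H_{a}(\zeta)\qquad\text{and}\qquad\sigma-\ell\mathsf{N}\in\partial f_{1}(\zeta).
\end{align}
This determines $\mathsf{N}$ unless $a=0$ and $\zeta=0$. In that event we let $\sigma-\ell\mathsf{N}$ be the point of $\partial f_{1}(0)$ nearest to $\sigma$. All these maps are Borel measurable.

The hypotheses on $f$ enter through a quantitative Fenchel inequality.

\begin{lemma}\label{lem:gap}
There is $c=c(f)>0$ such that the following holds.
\begin{enumerate}
\item For every $\xi$ with $f(\xi)<\infty$ there is $\Sigma\in X$ such that, whenever $\sigma\in\partial f(\zeta)$,
\begin{align*}
f(\xi)+f^{*}(\sigma)-\langle\sigma,\xi\rangle\geq c\Big(&\mathsf{m}(\xi)|\mathsf{P}(\xi)-\mathsf{N}(\zeta,\sigma)|^{2}\\
&+|\xi-\mathsf{e}(\xi)|\,|\Sigma-\sigma^{X}|^{2}+|\mathsf{e}(\xi)-\mathsf{e}(\zeta)|^{2}\Big).
\end{align*}
\item For every $\xi$ with $|\xi|=1$ and $f^{\infty}(\xi)<\infty$ there is $\Sigma\in X$ such that, whenever $\sigma\in\partial f(\zeta)$,
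\begin{align*}
f^{\infty}(\xi)-\langle\sigma,\xi\rangle\geq c\big(|\xi-\mathsf{N}(\zeta,\sigma)|^{2}+|\Sigma-\sigma^{X}|^{2}\big).
\end{align*}
\end{enumerate}
\end{lemma}

\subsection{Two Weak Type Estimates}
The next two lemmas are anisotropic forms of the Calder\'on--Zygmund estimate. We will need the precise dependence on the parameters.

\begin{lemma}\label{lem:CZ}
Let $0<\kappa\leq1$, and let $Z\in\R_{\mathrm{sym}}^{2\times2}$ be positive or negative definite with eigenvalues of modulus in $[\kappa^{2},3]$. Then there is a linear operator $\mathcal{T}_{Z}$ on $\hold_{c}^{\infty}(\R^{n};\R_{\mathrm{sym}}^{2\times2})$ with
\begin{align*}
|\{|\mathcal{T}_{Z}G|>\tau\}|\lesssim\frac{\|G\|_{\lebe^{1}}}{\kappa\tau}\quad\text{for }\tau>0,\qquad\|\mathcal{T}_{Z}G\|_{\lebe^{q}}\lesssim\frac{\|G\|_{\lebe^{q}}}{\kappa},
\end{align*}
such that $\omega(V)=\mathcal{T}_{Z}(\sg(V)'-gZ)$ for all $V\in\hold_{c}^{\infty}(\R^{n};\R^{n})$ and all $g\in\hold_{c}^{\infty}(\R^{n})$.
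\end{lemma}

\begin{lemma}\label{lem:necas}
Let $0<b\leq1$. Let a function $W$, a matrix field $M$ and a vector field $g$ be smooth and compactly supported in $\R^{n}$, with $\nabla W+\di M=g$. Suppose that, for some $\Xi\in\lebe^{1}(\R^{n})$,
\begin{align*}
M_{kj}=0\ \text{ if }j\geq3,\qquad|M_{kj}|\leq\Xi\ \text{ if }k\leq2,\qquad|M_{kj}|\leq\Xi/b\ \text{ if }k\geq3.
\end{align*}
Then, for all $\tau>0$,
\begin{align*}
|\{|W|>\tau\}|\lesssim\frac{\|\Xi\|_{\lebe^{1}}}{\tau}+\frac1b\Big(\frac{\|g\|_{\lebe^{1}}}{\tau}\Big)^{q}.
\end{align*}
\end{lemma}

\section{A Korn Inequality for Strains of Regular Direction}\label{sec:korn}
The result of this section makes no reference to minimality.

\begin{theorem}\label{thm:korn}
Let $u\in\bd(\ball_{3})$ satisfy
\begin{align*}
\E u=P\lambda+e\Ln,
\end{align*}
where $\lambda\geq0$ is a finite measure, $P\colon\ball_{3}\to\rsym$ is a Borel map with $|P|\leq1$, and $e\in\sobo^{1,2}(\ball_{3};\rsym)$. Suppose that there are $\Theta\geq0$ and a measurable map $N\colon\R^{n}\to\rsym$ with $|N|\leq1$ such that
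\begin{align}\label{eq:direction}
\int_{\ball_{3}}\fint_{\ball(x,\rho)}|P(x)-N(y)|^{2}\dif y\dif\lambda(x)\leq\Theta\rho^{2}\qquad\text{for all }0<\rho\leq1.
\end{align}
Then $u\in\bv(\ball_{1};\R^{n})$ and
\begin{align}\label{eq:korn}
\inf_{R\in\mathcal{R}}|\D(u-R)|(\ball_{1})\leq C(n)\big(\lambda(\ball_{3})+\Theta+\|e\|_{\sobo^{1,2}(\ball_{3})}\big).
\end{align}
\end{theorem}

\begin{proof}
We multiply $u,\lambda,e$ and $\Theta$ by a common factor and subtract a rigid deformation from $u$. By \eqref{eq:poincare}, we may thus assume that
\begin{align}\label{eq:normalised}
\lambda(\ball_{3})+\Theta+\|e\|_{\sobo^{1,2}(\ball_{3})}=1,\qquad\|u\|_{\lebe^{q}(\ball_{3})}\lesssim1.
\end{align}
Fix a dyadic number $r_{0}=r_{0}(n)$ with $10\sqrt n\,r_{0}\leq1$. For a dyadic number $s\leq r_{0}$, we define on $\ball_{5/2}$
\begin{align*}
v:=\phi_{s}*u,\qquad m:=\phi_{s}*\lambda,\qquad e_{s}:=\phi_{s}*e,\qquad N_{s}:=\phi_{s}*N,\qquad\omega:=\omega(v).
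\end{align*}
We will show that, uniformly in $s$,
\begin{align}\label{eq:goal}
\int_{\ball_{1}}\max\{\omega,0\}\dif x\lesssim1.
\end{align}
The hypotheses are invariant under permutations of the coordinates. Hence \eqref{eq:goal} bounds the skew-symmetric part of $\D v$ in $\lebe^{1}(\ball_{1})$. The symmetric part is bounded by \eqref{eq:normalised}, and \eqref{eq:korn} follows as $s\searrow0$. We prove \eqref{eq:goal} in seven steps.

\emph{Step 1. Preliminary estimates.} For dyadic $\rho\leq r_{0}$, let $\mathcal{D}_{\rho}$ be the family of half-open dyadic cubes of side length $\rho$ which meet $\ball_{2}$. For $Q\in\mathcal{D}_{\rho}$ put
\begin{align*}
\rho_{Q}:=\rho,\qquad Q^{*}:=5Q\subset\ball_{5/2},\qquad N_{Q}:=\fint_{Q^{*}}N\dif y,\qquad\beta_{Q}^{2}:=\fint_{Q^{*}}|N-N_{Q}|^{2}\dif y.
\end{align*}
We have $\fint_{Q^{*}}|P(x)-N(y)|^{2}\dif y=|P(x)-N_{Q}|^{2}+\beta_{Q}^{2}$, and the cubes $Q^{*}$ of one generation have bounded overlap. Thus \eqref{eq:direction}, with radius $5\sqrt n\,\rho$, gives
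\begin{align}\label{eq:cubes2}
\sum_{Q\in\mathcal{D}_{\rho}}\int_{Q^{*}}\big(|P-N_{Q}|^{2}+\beta_{Q}^{2}\big)\dif\lambda\lesssim\rho^{2}.
\end{align}
By the Cauchy--Schwarz inequality, also
\begin{align}\label{eq:cubes1}
\sum_{Q\in\mathcal{D}_{\rho}}\int_{Q^{*}}\big(|P-N_{Q}|+\beta_{Q}\big)\dif\lambda\lesssim\rho.
\end{align}

Next we need a commutator estimate of the kind used in \cite{DL}. Since $\sg(v)=\phi_{s}*(P\lambda)+e_{s}$, we have $\partial_{j}\sg(v)=N_{s}\partial_{j}m+G_{j}$, where
\begin{align*}
G_{j}(x):=\partial_{j}e_{s}(x)+\int\big(P(y)-N_{s}(x)\big)\partial_{j}\phi_{s}(x-y)\dif\lambda(y).
\end{align*}
On a cube $Q\in\mathcal{D}_{s}$ we have $|N_{s}-N_{Q}|+s|\nabla N_{s}|\lesssim\beta_{Q}$. Therefore
\begin{align*}
\int_{Q}\big(|G_{j}-\partial_{j}e_{s}|+m|\nabla N_{s}|\big)\dif x\lesssim\frac1s\int_{Q^{*}}\big(|P-N_{Q}|+\beta_{Q}\big)\dif\lambda.
\end{align*}
Define a matrix field $S$ by
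\begin{align*}
S_{k1}:=(N_{s})_{k2},\qquad S_{k2}:=-(N_{s})_{k1},\qquad S_{kj}:=0\quad\text{for }j\geq3.
\end{align*}
By \eqref{eq:compat}, $|\nabla\omega+S\nabla m|\lesssim|G_{1}|+|G_{2}|$. Summing over $Q$ and using \eqref{eq:cubes1}, we obtain
\begin{align}\label{eq:system}
\int_{\ball_{2}}\big(|\nabla\omega+S\nabla m|+m|\nabla N_{s}|+m\big)\dif x\lesssim1.
\end{align}

Lastly, we apply Lemma~\ref{lem:CZ} with $Z=I$ and $g=0$ to $V=\theta v$, where $\theta\in\hold_{c}^{\infty}(\ball_{5/2})$ equals one on $\ball_{2}$. This gives the first of the bounds
\begin{align}\label{eq:weak}
\sup_{\tau>0}\tau|\ball_{2}\cap\{|\omega|>\tau\}|\lesssim1,\qquad\|\omega\|_{\lebe^{\infty}(\ball_{2})}\lesssim s^{-n}.
\end{align}
The second one follows from \eqref{eq:normalised} and $\|\nabla\phi_{s}\|_{\lebe^{n}}\lesssim s^{-n}$.

\emph{Step 2. Reduction to a level set estimate.} On $\ball_{2}$ we define
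\begin{align*}
\delta:=\sqrt{\max\{-\det N_{s}',0\}},\qquad\alpha_{\pm}:=\omega\pm\delta m.
\end{align*}
For each dyadic $t\geq1$, choose $h_{t}\in\hold^{\infty}(\R)$ with $h_{t}=0$ on $(-\infty,t]$, $h_{t}=t$ on $[2t,\infty)$ and $0\leq h_{t}'\leq2$. Put
\begin{align*}
\Xi_{t}:=\frac{h_{t}(\alpha_{+})-h_{t}(\alpha_{-})}{\delta}\quad\text{on }\ball_{2}\cap\{\delta>0\},\qquad\Xi_{t}:=0\quad\text{elsewhere}.
\end{align*}
The function $\sum_{t}h_{t}$ is $2$-Lipschitz, and $\delta,\alpha_{\pm}$ do not depend on $t$. Hence
\begin{align}\label{eq:sumXi}
\Xi_{t}\geq0,\qquad\sum_{t}\Xi_{t}\leq4m.
\end{align}
We claim that there is a dyadic $t_{0}=t_{0}(n)$ such that, for all dyadic $t\geq t_{0}$,
\begin{align}\label{eq:level}
t\,|\ball_{1}\cap\{\omega>2t\}|\lesssim\|\Xi_{t}\|_{\lebe^{1}}+t^{-\frac{1}{50n}}.
\end{align}
By \eqref{eq:sumXi} and \eqref{eq:system}, summation of \eqref{eq:level} over $t$ gives \eqref{eq:goal}.

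From now on we fix $t\geq t_{0}$ and write $h:=h_{t}$. We put
\begin{align*}
\kappa:=t^{-\frac{1}{50n}},\qquad r:=\text{the dyadic number in }(\tfrac12\kappa^{20},\kappa^{20}].
\end{align*}
Since $q-1>\frac{47}{50n}$, we have
\begin{align}\label{eq:room}
\kappa^{-46}t^{-q}\leq\kappa/t.
\end{align}
We may suppose that the set in \eqref{eq:level} is non-empty. Then $s\lesssim t^{-1/n}$ by \eqref{eq:weak}, whereas $r>\frac12t^{-2/(5n)}$. Thus $s\leq r\leq r_{0}$ if $t_{0}$ is large.

We single out two finite families of cubes. The family of \emph{almost semidefinite cubes} is
\begin{align*}
\mathcal{E}_{1}:=\{Q\in\mathcal{D}_{r}\colon\det N_{Q}'\geq-\kappa^{4}\}.
\end{align*}
A cube $Q\in\mathcal{D}_{\rho}$ with $s\leq\rho\leq r$ is called \emph{rough} if $\beta_{Q}>\rho^{1/4}$. The family $\mathcal{E}_{2}$ consists of those maximal rough cubes which do not belong to $\mathcal{E}_{1}$. Its members are pairwise disjoint. We put $\mathcal{E}:=\mathcal{E}_{1}\cup\mathcal{E}_{2}$.

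Suppose that $x\in\ball_{2}$ lies in no cube of $\mathcal{E}$, and let $Q_{\rho}\in\mathcal{D}_{\rho}$ be the cube containing $x$. None of the cubes $Q_{\rho}$, $s\leq\rho\leq r$, is rough. Since $Q_{\rho}^{*}\subset Q_{2\rho}^{*}$, we have $|N_{Q_{\rho}}-N_{Q_{2\rho}}|\lesssim\beta_{Q_{2\rho}}$, and so
\begin{align*}
|N_{s}(x)-N_{Q_{r}}|\lesssim\sum_{s\leq\rho\leq r}\beta_{Q_{\rho}}\lesssim r^{1/4}\leq\kappa^{5}.
\end{align*}
Moreover, $\det N_{Q_{r}}'<-\kappa^{4}$. If $t_{0}$ is large, it follows that
\begin{align}\label{eq:hyperbolic}
\delta\geq\tfrac12\kappa^{2}\qquad\text{on }U:=\ball_{2}\setminus\bigcup_{Q\in\mathcal{E}}Q.
\end{align}

In the next two steps we find constants $\omega_{Q}\in\R$ such that
\begin{align}
\sum_{Q\in\mathcal{E}}|2Q\cap\{|\omega-\omega_{Q}|>t/4\}|&\lesssim\frac{\kappa}{t},\label{eq:exc1}\\
\sum_{Q\in\mathcal{E}}\frac{1}{\rho_{Q}}\int_{2Q}\big(|h(\omega)-h(\omega_{Q})|+m\big)\dif x&\lesssim\kappa^{-20}.\label{eq:exc2}
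\end{align}
For $Q\in\mathcal{E}$, let $\theta_{Q}$ be a smooth cut-off function supported in $3Q$, with $0\leq\theta_{Q}\leq1$, $\theta_{Q}=1$ near $\overline{2Q}$ and $|\nabla\theta_{Q}|\lesssim1/\rho_{Q}$. Since $s\leq\rho_{Q}$, the mollified quantities on $3Q$ only depend on the data in $Q^{*}$. In particular, $\int_{3Q}m\dif x\leq\lambda(Q^{*})$.

\emph{Step 3. Almost semidefinite cubes.} For $Q\in\mathcal{E}_{1}$ we put $\omega_{Q}:=0$. Either $N_{Q}'$ is semidefinite, or one of its eigenvalues has modulus at most $\kappa^{2}$. Hence, for a suitable choice of sign, $Z:=N_{Q}'\pm2\kappa^{2}I$ is admissible in Lemma~\ref{lem:CZ}. With $V=\theta_{Q}v$ and $g=\theta_{Q}m$, that lemma gives
\begin{align*}
\omega=\mathcal{T}_{Z}\big(\theta_{Q}\,\phi_{s}*((P'-Z)\lambda)\big)+\mathcal{T}_{Z}\big((\theta_{Q}e_{s}+v\odot\nabla\theta_{Q})'\big)\qquad\text{on }2Q.
\end{align*}
We use the weak type bound for the first term and the $\lebe^{q}$-bound for the second:
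\begin{align*}
|2Q\cap\{|\omega|>t/4\}|\lesssim\frac{1}{\kappa t}\int_{Q^{*}}\big(|P-N_{Q}|+\kappa^{2}\big)\dif\lambda+\frac{1}{(\kappa rt)^{q}}\int_{Q^{*}}\big(|e|^{q}+|u|^{q}\big)\dif x.
\end{align*}
By \eqref{eq:normalised}, \eqref{eq:cubes1} and \eqref{eq:room}, summation yields
\begin{align*}
\sum_{Q\in\mathcal{E}_{1}}|2Q\cap\{|\omega|>t/4\}|\lesssim\frac{r+\kappa^{2}}{\kappa t}+\kappa^{-42}t^{-q}\lesssim\frac{\kappa}{t}.
\end{align*}
This is \eqref{eq:exc1} for $\mathcal{E}_{1}$. Since $0\leq h\leq t$ and $h$ vanishes on $(-\infty,t]$, it also shows that $\sum_{Q\in\mathcal{E}_{1}}\int_{2Q}h(\omega)\dif x\lesssim1$. Therefore $\mathcal{E}_{1}$ contributes at most $C/r\lesssim\kappa^{-20}$ to \eqref{eq:exc2}.

\emph{Step 4. Rough cubes.} By \eqref{eq:cubes2} and the definition of roughness,
\begin{align}\label{eq:roughmass}
\sum_{Q\in\mathcal{E}_{2}\cap\mathcal{D}_{\rho}}\lambda(Q^{*})\lesssim\rho^{3/2}.
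\end{align}
Put $b_{Q}:=\int_{Q^{*}}|\nabla e|\dif x$, and let $\mathcal{M}$ be the Hardy--Littlewood maximal function of $|\nabla e|$, extended by zero outside $\ball_{3}$. Then $b_{Q}\lesssim\int_{Q}\mathcal{M}\dif x$. The cubes of $\mathcal{E}_{2}$ are disjoint and $\|\mathcal{M}\|_{\lebe^{2}}\lesssim1$. Together with \eqref{eq:roughmass}, this gives
\begin{align}\label{eq:roughsum}
\sum_{Q\in\mathcal{E}_{2}}\Big(\frac{\lambda(Q^{*})}{\rho_{Q}}+b_{Q}\Big)\lesssim1.
\end{align}

Fix $Q\in\mathcal{E}_{2}$ and let $e_{Q}$ be the mean of $e$ over $Q^{*}$. The Sobolev--Poincar\'e inequality gives $\|e_{s}-e_{Q}\|_{\lebe^{q}(3Q)}\lesssim b_{Q}$. By \eqref{eq:poincare}, there is $R_{Q}\in\mathcal{R}$ such that $v_{Q}(x):=v(x)-e_{Q}x-R_{Q}(x)$ satisfies
\begin{align*}
\|v_{Q}\|_{\lebe^{q}(3Q)}\lesssim\lambda(Q^{*})+\rho_{Q}b_{Q}.
\end{align*}
We put $\omega_{Q}:=\omega(R_{Q})$. As $e_{Q}$ is symmetric, $\omega(v_{Q})=\omega-\omega_{Q}$. Lemma~\ref{lem:CZ}, applied to $\theta_{Q}v_{Q}$, shows that $\omega-\omega_{Q}=\omega_{Q}^{1}+\omega_{Q}^{2}$ on $2Q$, where
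\begin{align*}
\omega_{Q}^{1}:=\mathcal{T}_{I}\big(\theta_{Q}\,\phi_{s}*(P'\lambda)\big),\qquad\omega_{Q}^{2}:=\mathcal{T}_{I}\big((\theta_{Q}(e_{s}-e_{Q})+v_{Q}\odot\nabla\theta_{Q})'\big).
\end{align*}
These functions satisfy
\begin{align}\label{eq:roughparts}
|\{|\omega_{Q}^{1}|>\tau\}|\lesssim\frac{\lambda(Q^{*})}{\tau},\qquad\|\omega_{Q}^{2}\|_{\lebe^{1}(2Q)}\lesssim\rho_{Q}\|\omega_{Q}^{2}\|_{\lebe^{q}}\lesssim\lambda(Q^{*})+\rho_{Q}b_{Q}.
\end{align}
By \eqref{eq:roughsum} and $\rho_{Q}\leq r$, the family $\mathcal{E}_{2}$ thus contributes at most $Cr/t\lesssim\kappa/t$ to \eqref{eq:exc1}.

For \eqref{eq:exc2}, we note that $|h(\omega)-h(\omega_{Q})|\leq2\min\{t,|\omega_{Q}^{1}|\}+2|\omega_{Q}^{2}|$ on $2Q$. The terms containing $\omega_{Q}^{2}$ and $m$ contribute at most a constant, by \eqref{eq:roughsum} and \eqref{eq:roughparts}. For the remaining terms, the layer cake formula and \eqref{eq:roughmass} give
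\begin{align*}
\sum_{Q\in\mathcal{E}_{2}\cap\mathcal{D}_{\rho}}\frac1\rho\int_{2Q}\min\{t,|\omega_{Q}^{1}|\}\dif x\lesssim\frac1\rho\int_{0}^{t}\min\Big\{1,\frac{\rho^{3/2}}{\tau}\Big\}\dif\tau\lesssim\rho^{1/2}\log\frac{t}{\rho}.
\end{align*}
The sum over dyadic $\rho\leq r$ is at most $C\log t\lesssim\kappa^{-20}$. This establishes \eqref{eq:exc1} and \eqref{eq:exc2}.

\emph{Step 5. Truncation in the hyperbolic region.} We work on the open set $\ball_{2}\cap\{\delta>0\}$, where $\delta$ is smooth and $\delta\leq1$. The upper left $2\times2$ block of $S$ has trace zero and determinant $-\delta^{2}$. Its square is therefore $\delta^{2}I$. Since only the first two columns of $S$ are non-zero, the upper left block of $S^{2}$ is $\delta^{2}I$ and $S^{3}=\delta^{2}S$. Consequently, the matrices
\begin{align*}
\Pi_{\pm}:=\frac{S^{2}\pm\delta S}{2\delta^{2}},\qquad\Pi_{0}:=I-\Pi_{+}-\Pi_{-}
\end{align*}
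satisfy $\Pi_{\pm}S=\pm\delta\Pi_{\pm}$ and $\Pi_{0}S=0$. We define
\begin{align*}
M:=\sum_{\pm}\big(h(\alpha_{\pm})-h(\omega)\big)\Pi_{\pm}.
\end{align*}
Writing $G:=\nabla\omega+S\nabla m$, we have $\Pi_{0}\nabla\omega=\Pi_{0}G$ and $\Pi_{\pm}\nabla\alpha_{\pm}=\Pi_{\pm}(G\pm m\nabla\delta)$. The product rule now gives the key identity
\begin{align*}
\nabla(h(\omega))+\di M=h'(\omega)\Pi_{0}G&+\sum_{\pm}h'(\alpha_{\pm})\Pi_{\pm}(G\pm m\nabla\delta)\\
&+\sum_{\pm}\big(h(\alpha_{\pm})-h(\omega)\big)\di\Pi_{\pm}.
\end{align*}
On its right-hand side, $\nabla\omega$ and $\nabla m$ only occur through $G$. Moreover,
\begin{align*}
|\Pi_{0}|+|\Pi_{\pm}|\lesssim\delta^{-2},\quad|\nabla\delta|\lesssim\delta^{-1}|\nabla N_{s}|,\quad|\nabla\Pi_{\pm}|\lesssim\delta^{-4}|\nabla N_{s}|,\quad|h(\alpha_{\pm})-h(\omega)|\leq2\delta m.
\end{align*}
Hence \eqref{eq:system} and \eqref{eq:hyperbolic} imply
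\begin{align}\label{eq:entropy}
\int_{U}|\nabla(h(\omega))+\di M|\dif x\lesssim\kappa^{-6}.
\end{align}

We also need the size of $M$. Since $h$ is non-decreasing, $|h(\alpha_{\pm})-h(\omega)|\leq\delta\,\Xi_{t}$. The first two rows of $\Pi_{\pm}$ are bounded by $C/\delta$, and the other rows by $C/\delta^{2}$. Thus, on $U$,
\begin{align}\label{eq:Msize}
M_{kj}=0\ \text{ if }j\geq3,\qquad|M_{kj}|\lesssim\Xi_{t}\ \text{ if }k\leq2,\qquad|M_{kj}|\lesssim\kappa^{-2}\Xi_{t}\ \text{ if }k\geq3.
\end{align}

\emph{Step 6. Removal of the exceptional cubes.} Enumerate $\mathcal{E}=\{Q_{1},\dots,Q_{J}\}$ so that the side lengths $\rho_{i}$ are non-increasing, and write $\omega_{i}:=\omega_{Q_{i}}$. Choose smooth functions $0\leq\zeta_{i}\leq1$ supported in $2Q_{i}$, equal to one near $\overline{Q_{i}}$, and with $|\nabla\zeta_{i}|\lesssim1/\rho_{i}$. Put
\begin{align*}
\psi_{i}:=\zeta_{i}\prod_{j<i}(1-\zeta_{j})\quad\text{for }1\leq i\leq J,\qquad\psi_{0}:=\prod_{j=1}^{J}(1-\zeta_{j})=1-\sum_{i=1}^{J}\psi_{i}.
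\end{align*}
Each point lies in a bounded number of cubes $2Q_{j}$ of any given size. By the choice of the ordering, a geometric series gives $|\nabla\psi_{i}|\lesssim1/\rho_{i}$ for $i\geq1$.

Fix $\chi\in\hold_{c}^{\infty}(\ball_{2};[0,1])$ with $\chi=1$ on $\ball_{1}$, and define
\begin{align*}
w:=h(\omega)+\sum_{i=1}^{J}\psi_{i}\big(h(\omega_{i})-h(\omega)\big),\qquad W:=\chi w.
\end{align*}
The support of $\chi\psi_{0}$ is a compact subset of $U$. Thus $\chi\psi_{0}M$ is smooth on $\R^{n}$, and we have $\nabla W+\di(\chi\psi_{0}M)=g$ with
\begin{align*}
g:=w\nabla\chi+\chi\psi_{0}\big(\nabla(h(\omega))+\di M\big)+M\nabla(\chi\psi_{0})+\chi\sum_{i=1}^{J}\big(h(\omega_{i})-h(\omega)\big)\nabla\psi_{i}.
\end{align*}
We estimate these four terms in $\lebe^{1}$. By \eqref{eq:weak}, $\int_{\ball_{2}}h(\omega)\dif x\lesssim1$. Hence \eqref{eq:exc2} bounds the first and the last term by $C\kappa^{-20}$. The second term is covered by \eqref{eq:entropy}. For the third one, we use $|M|\lesssim\kappa^{-2}m$, which follows from \eqref{eq:sumXi} and \eqref{eq:Msize}, and then \eqref{eq:exc2} again. Altogether,
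\begin{align*}
\|g\|_{\lebe^{1}}\lesssim\kappa^{-22}.
\end{align*}

\emph{Step 7. Conclusion.} By \eqref{eq:Msize}, Lemma~\ref{lem:necas} applies with $b=\kappa^{2}$ and $\Xi=C\,\Xi_{t}$. Using $q\leq2$ and \eqref{eq:room}, we find
\begin{align}\label{eq:Wlevel}
|\{W>t/4\}|\lesssim\frac{\|\Xi_{t}\|_{\lebe^{1}}}{t}+\kappa^{-46}t^{-q}\leq\frac{\|\Xi_{t}\|_{\lebe^{1}}+\kappa}{t}.
\end{align}
Let $x\in\ball_{1}$ satisfy $\omega(x)>2t$ and lie in none of the sets from \eqref{eq:exc1}. Then $h(\omega(x))=t$, and $|h(\omega_{i})-h(\omega(x))|\leq t/2$ whenever $\psi_{i}(x)>0$. Hence $W(x)\geq t/2$. Therefore \eqref{eq:exc1} and \eqref{eq:Wlevel} imply \eqref{eq:level}, and the theorem follows.
\end{proof}

\section{Regularity of Minimisers}\label{sec:main}
In Sections~\ref{sec:stress} and \ref{sec:dir}, the integrand $f$ is as in one of the cases (L), (H), (R), and $u$ is a local minimiser on $\Omega=\ball_{6}$. Implicit constants may now also depend on $f$ and on an upper bound for $\|F\|_{\sobo^{2,\infty}(\ball_{6})}$.

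\subsection{The Stress}\label{sec:stress}
We begin with a localised form of the usual duality relations, cf.~\cite{Temam,FS}.

\begin{lemma}\label{lem:stress}
There is a map $\sigma\colon\ball_{6}\to\rsym$, belonging to $\lebe^{p}$ for all $p<\infty$, such that $\sigma\in\partial f(\Ea u)$ a.e., $\di\sigma=-F$, and
\begin{align}\label{eq:energy}
\int\eta\dif f[\E u]+\int\eta f^{*}(\sigma)\dif x=\int\eta\langle F,u\rangle\dif x-\int\langle\sigma,u\odot\nabla\eta\rangle\dif x
\end{align}
for all $\eta\in\hold_{c}^{\infty}(\ball_{6})$.
\end{lemma}

\begin{proof}
Let $Y:=\lebe^{1}(\ball_{6};X)$ in cases (L) and (R), and $Y:=\lebe^{1}(\ball_{6};X)\oplus\lebe^{2}(\ball_{6})I$ in case (H). Then $\Ea u\in Y$. The functional $\mathcal{I}(G):=\int f(G)\dif x$ is convex on $Y$ and bounded on bounded sets. Its directional derivative $\mathcal{I}'(\Ea u;\cdot)$ is therefore sublinear and continuous.

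Consider the linear space of pairs $(\eta,w)$ such that $\eta\in\hold_{c}^{\infty}(\ball_{6})$, the map $w\in\sobo^{1,q}(\ball_{6};\R^{n})$ has compact support, and
\begin{align*}
G(\eta,w):=\eta\Ea u+u\odot\nabla\eta+\sg(w)\in Y.
\end{align*}
For $\varphi:=\eta u+w$, the measure $\E(u+\tau\varphi)$ has density $\Ea u+\tau G(\eta,w)$ and singular part $(1+\tau\eta)\E^{s}u$. Using $\tau\varphi$ in \eqref{eq:locmin} and letting $\tau\searrow0$, we get
\begin{align*}
\mathcal{L}(\eta,w):=\int\langle F,\eta u+w\rangle\dif x-\int\eta\dif f^{\infty}[\E^{s}u]\leq\mathcal{I}'(\Ea u;G(\eta,w)).
\end{align*}
In particular, the linear form $\mathcal{L}$ vanishes on the kernel of $G$. The Hahn--Banach theorem provides $\sigma\in Y^{*}$ with $\sigma\leq\mathcal{I}'(\Ea u;\cdot)$ and
\begin{align}\label{eq:HB}
\int\langle\sigma,G(\eta,w)\rangle\dif x=\mathcal{L}(\eta,w)\qquad\text{for all admissible }(\eta,w).
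\end{align}
Thus $\sigma\in\partial\mathcal{I}(\Ea u)$. Comparing $\Ea u$ with maps that are constant on a measurable set and equal to $\Ea u$ elsewhere, we see that $\sigma\in\partial f(\Ea u)$ a.e.

In cases (L) and (H), the choice $\eta=0$ in \eqref{eq:HB} gives $\di\sigma=-F$. In case (R), it shows that $\di\sigma+F$ annihilates the solenoidal test fields. We then add a pressure $\pi I$ to $\sigma$ so that $\di\sigma=-F$. This affects neither \eqref{eq:HB} nor the inclusion $\sigma\in\partial f(\Ea u)$. In all cases $\sigma^{X}$ is bounded, and so Ne\v{c}as' theorem gives $\sigma\in\lebe^{p}$ for all $p<\infty$. It follows that
\begin{align}\label{eq:weakdiv}
\int\langle\sigma,\sg(w)\rangle\dif x=\int\langle F,w\rangle\dif x\qquad\text{for all compactly supported }w\in\sobo^{1,q}(\ball_{6};\R^{n}).
\end{align}

Every $\eta\in\hold_{c}^{\infty}(\ball_{6})$ belongs to an admissible pair. In case (L) we take $w=0$. Otherwise we fix $\theta\in\hold_{c}^{\infty}(\ball_{6})$ with integral one, and solve
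\begin{align*}
\di w=-\langle u,\nabla\eta\rangle+\theta\int\langle u,\nabla\eta\rangle\dif x
\end{align*}
by Bogovski\u{\i}'s theorem. In case (R) the last integral vanishes, because $\di u=0$. Thus $G(\eta,w)\in Y$. We subtract \eqref{eq:weakdiv} from \eqref{eq:HB} and insert $\langle\sigma,\Ea u\rangle=f(\Ea u)+f^{*}(\sigma)$ to obtain \eqref{eq:energy}.
\end{proof}

\subsection{The Direction of the Strain}\label{sec:dir}
With the notation of Section~\ref{sec:convex}, we put
\begin{align*}
\lambda:=\mathsf{m}(\Ea u)\Ln+|\E^{s}u|,\qquad e:=\mathsf{e}(\Ea u),\qquad N:=\mathsf{N}(\Ea u,\sigma),
\end{align*}
and extend $N$ by zero outside $\ball_{6}$. Let $P:=\dif\E^{s}u/\dif|\E^{s}u|$ on a Lebesgue null set which carries $\E^{s}u$, and $P:=\mathsf{P}(\Ea u)$ elsewhere. Then $\E u=P\lambda+e\Ln$. We abbreviate
\begin{align*}
\mathfrak{M}:=1+|\E u|(\ball_{6})+\int_{\ball_{6}}|e|^{2}\dif x,
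\end{align*}
and note that $\lambda(\ball_{6})+\|f^{*}(\sigma)\|_{\lebe^{1}(\ball_{6})}\lesssim\mathfrak{M}$.

\begin{proposition}\label{prop:direction}
Condition \eqref{eq:direction} holds with $\Theta\lesssim\mathfrak{M}$. Moreover, $\|e\|_{\sobo^{1,2}(\ball_{3})}^{2}\lesssim\mathfrak{M}$.
\end{proposition}

The integrations by parts in Step 3 below are those of the classical stress estimate \cite{Seregin,BF,FS}. By applying them to an average of $\sigma$, we avoid any approximation of the variational problem.

\begin{proof}
Subtracting a rigid deformation preserves \eqref{eq:locmin} and \eqref{eq:energy}. We may therefore assume that $\|u\|_{\lebe^{q}(\ball_{6})}\lesssim\mathfrak{M}$. Fix $\eta\in\hold_{c}^{\infty}(\ball_{4};[0,1])$ with $\eta=1$ on $\ball_{3}$ and $|\nabla\eta|^{2}\lesssim\eta$, and let $0<\rho\leq1$.

Let $k$ be the probability density which is a multiple of $|x|^{1-n}$ on $\ball_{1}$ and vanishes elsewhere. Let $\Psi$ be the radial function which vanishes outside $\ball_{1}$ and satisfies $\nabla\Psi(x)=(1-|x|)k(x)x/|x|$. Since $\int_{\ball_{r}}k\dif x=r$ for $r\leq1$, we have $\Delta\Psi=\delta_{0}-k$, where $\delta_{0}$ is the Dirac mass. The rescaled kernels $k_{\rho}:=\rho^{-n}k(\cdot/\rho)$ and $\Psi_{\rho}:=\rho^{-n}\Psi(\cdot/\rho)$ thus satisfy
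\begin{align}\label{eq:kernel}
\rho^{2}\Delta\Psi_{\rho}=\delta_{0}-k_{\rho},\qquad\rho|\nabla\Psi_{\rho}|\leq k_{\rho},\qquad k_{\rho}\gtrsim\rho^{-n}\ \text{ on }\ball_{\rho}.
\end{align}
As $k\in\lebe^{p}$ for $p<q$, the convolution of $k_{\rho}$ or $\nabla\Psi_{\rho}$ with an $\lebe^{2n}$-function is continuous. We estimate the finite quantity
\begin{align*}
\mathbf{G}:=\int\eta\dif f[\E u]+\int(k_{\rho}*\eta)f^{*}(\sigma)\dif x-\int\eta\langle k_{\rho}*\sigma,\dif\E u\rangle
\end{align*}
from below and from above.

\emph{Step 1. The lower bound.} By Fubini's theorem,
\begin{align*}
\mathbf{G}={}&\int\eta(x)\int k_{\rho}(x-y)\big(f(\Ea u(x))+f^{*}(\sigma(y))-\langle\sigma(y),\Ea u(x)\rangle\big)\dif y\dif x\\
&+\int\eta(x)\int k_{\rho}(x-y)\big(f^{\infty}(P(x))-\langle\sigma(y),P(x)\rangle\big)\dif y\dif|\E^{s}u|(x).
\end{align*}
Define a bounded continuous function $V\geq0$ on $\ball_{5}$ by
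\begin{align*}
V(x)^{2}:=\min_{\Sigma\in X}\int k_{\rho}(x-y)|\sigma^{X}(y)-\Sigma|^{2}\dif y.
\end{align*}
Lemma~\ref{lem:gap} gives $\mathbf{I}+\mathbf{II}+\mathbf{III}\lesssim\mathbf{G}$, where
\begin{align*}
\mathbf{I}&:=\int\eta(x)\int k_{\rho}(x-y)|P(x)-N(y)|^{2}\dif y\dif\lambda(x),\qquad\mathbf{II}:=\int\eta V^{2}|P|\dif\lambda,\\
\mathbf{III}&:=\int\eta(x)\int k_{\rho}(x-y)|e(x)-e(y)|^{2}\dif y\dif x.
\end{align*}
In case (H) we have $e=\A\sigma$, and hence $\int\eta V^{2}\dif x\lesssim\mathbf{III}$. In the other cases $e=0$. Since $|\E u|\leq|P|\lambda+|e|\Ln$, the Cauchy--Schwarz inequality gives in all cases
\begin{align}\label{eq:absorb}
\int|\nabla\eta|V\dif|\E u|\lesssim(\mathfrak{M}\,\mathbf{G})^{1/2}.
\end{align}

\emph{Step 2. Recasting $\mathbf{G}$.} Let $\sigma_{0}$ be the diagonal matrix field with entries
\begin{align*}
(\sigma_{0})_{ii}(x):=\pi_{0}-\int_{0}^{x_{i}}F_{i}(x_{1},\dots,x_{i-1},\tau,x_{i+1},\dots,x_{n})\dif\tau,
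\end{align*}
where $\pi_{0}\in\R$. Then $|\nabla\sigma_{0}|+|\nabla^{2}\sigma_{0}|\lesssim1$, and $\widetilde{\sigma}:=\sigma-\sigma_{0}$ is solenoidal. In case (L) we take $\pi_{0}=0$, so that $\|\widetilde{\sigma}\|_{\lebe^{\infty}}\lesssim1$. Otherwise we choose $\pi_{0}$ such that $\tr\widetilde{\sigma}$ has mean zero on $\ball_{6}$. Since $|\widetilde{\sigma}^{D}|\lesssim1$, Ne\v{c}as' theorem then gives $\|\widetilde{\sigma}\|_{\lebe^{2n}(\ball_{6})}\lesssim1$.

Integration by parts shows that the right-hand side of \eqref{eq:energy} equals
\begin{align*}
\int\eta\langle\sigma_{0},\dif\E u\rangle-\int\langle\widetilde{\sigma},u\odot\nabla\eta\rangle\dif x.
\end{align*}
As $k_{\rho}*\widetilde{\sigma}$ is continuous and solenoidal on $\ball_{5}$, we also have
\begin{align*}
\int\eta\langle k_{\rho}*\widetilde{\sigma},\dif\E u\rangle=-\int\langle k_{\rho}*\widetilde{\sigma},u\odot\nabla\eta\rangle\dif x.
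\end{align*}
Put $T:=\Psi_{\rho}*\widetilde{\sigma}\in\hold^{1}(\ball_{5};\rsym)$. Then $\di T=0$ and $\rho^{2}\Delta T=\widetilde{\sigma}-k_{\rho}*\widetilde{\sigma}$. Hence
\begin{align}\label{eq:recast}
\mathbf{G}=\int(k_{\rho}*\eta-\eta)f^{*}(\sigma)\dif x+\int\eta\langle\sigma_{0}-k_{\rho}*\sigma_{0},\dif\E u\rangle-\rho^{2}\int\langle\Delta T,u\odot\nabla\eta\rangle\dif x.
\end{align}
Since $k$ is even, the first two terms are bounded by $C\rho^{2}\mathfrak{M}$.

\emph{Step 3. The upper bound.} With summation over repeated indices, we claim that
\begin{align}\label{eq:parts}
\begin{split}
-\int\langle\Delta T,u\odot\nabla\eta\rangle\dif x={}&\int\partial_{j}\eta\,(2\partial_{l}T_{ij}-\partial_{j}T_{il})\dif(\E u)_{il}\\
&-\int T_{ij}\,\partial_{ij}\eta\dif(\di u)-\int T_{ij}u_{l}\,\partial_{ijl}\eta\dif x.
\end{split}
\end{align}
Since $T\in\hold^{1}$, $\Delta T\in\lebe^{n}$ and $u\in\lebe^{q}$, mollification reduces \eqref{eq:parts} to smooth $T$ and $u$. In that case, the symmetry of $T$ and $\di T=0$ give
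\begin{align*}
-\int\langle\Delta T,u\odot\nabla\eta\rangle\dif x=\int\eta\langle\Delta T,\sg(u)\rangle\dif x=\int\partial_{j}\eta\,\partial_{l}T_{ij}\,\partial_{l}u_{i}\dif x-\int\partial_{l}\eta\,\partial_{l}T_{ij}\,\sg(u)_{ij}\dif x.
\end{align*}
We insert $\partial_{l}u_{i}=2\sg(u)_{il}-\partial_{i}u_{l}$ and observe that
\begin{align*}
-\int\partial_{j}\eta\,\partial_{l}T_{ij}\,\partial_{i}u_{l}\dif x=\int\partial_{ij}\eta\,\partial_{l}T_{ij}\,u_{l}\dif x=-\int T_{ij}\,\partial_{l}(u_{l}\,\partial_{ij}\eta)\dif x.
\end{align*}
This proves \eqref{eq:parts}.

The last two terms of \eqref{eq:parts} are bounded by $C\mathfrak{M}$. Indeed, $\|T\|_{\lebe^{2n}(\ball_{5})}\lesssim1$ and $\|u\|_{\lebe^{q}}\lesssim\mathfrak{M}$ in all cases. For the term containing $\di u$, we use $|T|\lesssim1$ in case (L), $\di u=\tr e$ in case (H), and $\di u=0$ in case (R).

Since $\nabla\Psi_{\rho}$ has mean zero, we have for every $\Sigma\in X$
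\begin{align*}
\partial_{l}T^{X}(x)=\int\partial_{l}\Psi_{\rho}(x-y)\big(\sigma^{X}(y)-\Sigma-\sigma_{0}^{X}(y)+\sigma_{0}^{X}(x)\big)\dif y.
\end{align*}
By \eqref{eq:kernel}, this yields $\rho|\nabla T^{X}|\lesssim V+\rho$. If $X=\rdev$, then $\nabla\tr T=-n\di T^{D}$. Thus $\rho|\nabla T|\lesssim V+\rho$ in all cases. From \eqref{eq:recast}, \eqref{eq:parts} and \eqref{eq:absorb} we infer
\begin{align*}
\mathbf{G}\lesssim\rho^{2}\mathfrak{M}+\rho\int|\nabla\eta|V\dif|\E u|\lesssim\rho^{2}\mathfrak{M}+\rho(\mathfrak{M}\,\mathbf{G})^{1/2}.
\end{align*}
Hence $\mathbf{I}+\mathbf{III}\lesssim\mathbf{G}\lesssim\rho^{2}\mathfrak{M}$.

By \eqref{eq:kernel}, the bound on $\mathbf{I}$ gives \eqref{eq:direction}. Furthermore,
\begin{align*}
\int_{\ball_{3}}|\nabla(\phi_{\rho}*e)|^{2}\dif x\lesssim\frac{1}{\rho^{2}}\int_{\ball_{3}}\fint_{\ball(x,\rho)}|e(x)-e(y)|^{2}\dif y\dif x\lesssim\frac{\mathbf{III}}{\rho^{2}}\lesssim\mathfrak{M}.
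\end{align*}
Letting $\rho\searrow0$, we obtain the assertion on $e$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:linear} and \ref{thm:hencky}}
The interior estimate provided by the preceding results is scale invariant and linear in the energy. It can therefore be summed up to the boundary.

\begin{proof}[Proof of Theorems~\ref{thm:linear} and \ref{thm:hencky}]
Implicit constants now depend on $f$, $\Omega$ and $\|F\|_{\sobo^{2,\infty}}$. Let $u$ be a local minimiser on $\Omega$, and put
\begin{align*}
\mathfrak{m}:=(1+|\mathsf{e}(\Ea u)|^{2})\Ln+|\E u|.
\end{align*}
By \eqref{eq:ebound}, $\mathfrak{m}(\Omega)$ is bounded by the right-hand side of \eqref{eq:estlinear} or \eqref{eq:esthencky}, respectively.

Choose a Whitney covering of $\Omega$ by balls $\ball^{i}=\ball(x_{i},r_{i})$ with $r_{i}=\frac{1}{12}\dista(x_{i},\partial\Omega)$, such that the balls $\frac12\ball^{i}$ cover $\Omega$ and the balls $6\ball^{i}$ have bounded overlap. Let $(\theta_{i})$ be a smooth partition of unity subordinate to $(\ball^{i})$ with $|\nabla\theta_{i}|\lesssim1/r_{i}$.

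The map $x\mapsto u(x_{i}+r_{i}x)/r_{i}$ is a local minimiser on $\ball_{6}$ for the same integrand and the force $r_{i}F(x_{i}+r_{i}\,\cdot)$. These forces are uniformly bounded in $\sobo^{2,\infty}(\ball_{6})$. We apply Proposition~\ref{prop:direction} and Theorem~\ref{thm:korn}, use $\mathfrak{M}^{1/2}\leq\mathfrak{M}$, and scale back. This shows that $u\in\bv_{\locc}(\Omega;\R^{n})$, and that there are skew-symmetric matrices $A_{i}$ with
\begin{align*}
|\D u-A_{i}\Ln|(\ball^{i})\lesssim\mathfrak{m}(6\ball^{i}).
\end{align*}

Put $A:=\sum_{i}\theta_{i}A_{i}$. As measures on $\Omega$,
\begin{align*}
\D u-A\Ln=\sum_{i}\theta_{i}(\D u-A_{i}\Ln),\qquad(\partial_{j}A)\Ln=\sum_{i}\partial_{j}\theta_{i}\,(A_{i}\Ln-\D u).
\end{align*}
Consequently,
\begin{align*}
|\D u-A\Ln|(\Omega)+\int_{\Omega}\dista(x,\partial\Omega)|\nabla A|\dif x\lesssim\sum_{i}\mathfrak{m}(6\ball^{i})\lesssim\mathfrak{m}(\Omega).
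\end{align*}
On a bounded Lipschitz domain, every $g\in\sobo_{\locc}^{1,1}(\Omega)$ satisfies the weighted Poincar\'e inequality \cite{BS}
\begin{align*}
\inf_{c\in\R}\|g-c\|_{\lebe^{1}(\Omega)}\leq C(\Omega)\int_{\Omega}\dista(x,\partial\Omega)|\nabla g|\dif x.
\end{align*}
Applying it to the entries of $A$, we find a constant skew-symmetric matrix $A_{0}$ with $\|A-A_{0}\|_{\lebe^{1}(\Omega)}\lesssim\mathfrak{m}(\Omega)$. Hence $|\D u-A_{0}\Ln|(\Omega)\lesssim\mathfrak{m}(\Omega)$, which proves both theorems.
\end{proof}

\subsection{Minimisers of Unbounded Variation}
The construction for Theorem~\ref{thm:counter} is based on a Riesz product. Such products were applied to Ornstein's Non-Inequality by \textsc{Kazaniecki \& Wojciechowski} \cite{KW}. Here we use their positivity to confine the strain to a cone. The last part of the construction is an instance of \textsc{Grothendieck}'s double limit argument \cite{Gro}.

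\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We first work in $\R^{2}$. For positive integers $L_{k}$ with $L_{k+1}\geq3L_{k}$, let $\gamma_{k}:=L_{k}\be_{1}$ for odd $k$ and $\gamma_{k}:=L_{k}\be_{2}$ for even $k$. Put $\Phi_{0}:=1$ and
\begin{align*}
d_{k}:=\Phi_{k-1}\cos\langle\gamma_{k},\cdot\rangle,\qquad\Phi_{k}:=\Phi_{k-1}+d_{k},\qquad w_{k}:=\frac{(-1)^{k+1}}{L_{k}^{2}}(\partial_{2}d_{k},-\partial_{1}d_{k}).
\end{align*}
The fields $w_{k}$ are solenoidal. Once $L_{1},\dots,L_{k-1}$ are fixed, every term of $\D w_{k}$ in which a derivative falls on $\Phi_{k-1}$ is of order $1/L_{k}$. We may therefore choose the $L_{k}$ inductively such that, everywhere on $\R^{2}$,
\begin{align}\label{eq:errors}
|w_{k}|+|\sg(w_{k})-d_{k}\,\be_{1}\odot\be_{2}|+|2\omega(w_{k})-(-1)^{k}d_{k}|\leq2^{-k}\vartheta.
\end{align}

The finite sums $\sum_{k}\epsilon_{k}\gamma_{k}$ with $\epsilon_{k}\in\{-1,0,1\}$ are pairwise distinct. Hence the periodic functions $\Phi_{k}\geq0$ have mean one, and each of their Fourier coefficients is eventually constant. They thus converge weakly* to a periodic measure $\Phi\geq0$. The map
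\begin{align*}
u(x):=2x_{2}\be_{1}+\sum_{k\geq1}w_{k}(x)
\end{align*}
is continuous and solenoidal. By \eqref{eq:errors},
\begin{align*}
\E u=(\be_{1}\odot\be_{2})(\Phi+\mathscr{L}^{2})+b\,\mathscr{L}^{2}\qquad\text{with }\tr b=0,\quad|b|\leq\vartheta.
\end{align*}
Therefore $\dif\E u/\dif|\E u|\in\Gamma_{\vartheta}$ holds $|\E u|$-a.e.

Suppose that $u\in\bv_{\locc}(\R^{2};\R^{2})$. By \eqref{eq:errors}, the periodic distribution $\nu:=\sum_{k}(-1)^{k}d_{k}$ is then a finite measure on the torus $\mathbb{T}^{2}=(\R/2\pi\mathbb{Z})^{2}$. Let $j$ be even and $k$ be odd. The frequency $\gamma_{j}-\gamma_{k}$ occurs only in $d_{\max\{j,k\}}$, and there with coefficient $\frac14$. Hence
\begin{align}\label{eq:double}
\frac{1}{4\pi^{2}}\int_{\mathbb{T}^{2}}\mathrm{e}^{-\mathrm{i}\langle\gamma_{j},x\rangle}\mathrm{e}^{\mathrm{i}\langle\gamma_{k},x\rangle}\dif\nu(x)=\tfrac14\operatorname{sgn}(j-k).
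\end{align}
Pass to subsequences of the even and of the odd indices along which the two exponentials converge weakly in $\lebe^{2}(|\nu|)$. The two iterated limits of the left-hand side of \eqref{eq:double} then coincide. Those of the right-hand side are $\frac14$ and $-\frac14$, which is a contradiction. By periodicity, $u\notin\bv((0,4\pi)^{2};\R^{2})$.

We now regard $u$ as a map $\R^{n}\to\R^{n}$ which does not depend on $x_{3},\dots,x_{n}$ and whose last $n-2$ components vanish. After a translation and a dilation, $u\in\bd(\Omega)\setminus\bv_{\locc}(\Omega;\R^{n})$. The direction of $\E u$ still lies in $\Gamma_{\vartheta}$.

Ad (a). Let $u_{0}$ have the same trace as $u$. For $v\in\bd(\Omega)$, the Gauss--Green formula gives
\begin{align*}
\overline{\mathfrak{F}}_{u_{0}}[v]&\geq\langle\sigma_{*},\E v(\Omega)\rangle+\int_{\partial\Omega}\langle\sigma_{*},(u-v)\odot\nu_{\partial\Omega}\rangle\dif\mathcal{H}^{n-1}=\langle\sigma_{*},\E u(\Omega)\rangle=\overline{\mathfrak{F}}_{u_{0}}[u].
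\end{align*}

Ad (b). We have $f\geq\langle\sigma_{*},\cdot\rangle-f^{*}(\sigma_{*})$ with equality on $\A\sigma_{*}+\Gamma_{\vartheta}$, and $f^{\infty}\geq\langle\sigma_{*},\cdot\rangle$ with equality on $\Gamma_{\vartheta}$. Since $\E\varphi(\Omega)=0$ for compactly supported $\varphi\in\bd(\Omega)$, the map $u+(\A\sigma_{*})x$ satisfies \eqref{eq:locmin}.
\end{proof}

\begin{remark}\label{rem:optimal}
Let $f$ be any Hencky integrand, and choose $\sigma_{*}\in\partial K$ at which $\be_{1}\odot\be_{2}$ is an outer normal. The argument for (b) shows that $x\mapsto(\A\sigma_{*})x+g(x_{2})\be_{1}$ is a local minimiser for \emph{every} bounded, non-decreasing $g\colon\R\to\R$. Likewise, $g(x_{2})\be_{1}$ is a local minimiser for $f=|\cdot|$. Thus the minimisers in Theorems~\ref{thm:linear} and \ref{thm:hencky} can have Cantor parts and dense jump sets. Irregular solutions of this kind are well known in plasticity, cf.~\cite{Demyanov}.
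\end{remark}

\begin{remark}
Our results do not cover the Tresca criterion in dimensions $n\geq3$, nor $\mu$-elliptic integrands which violate \eqref{eq:T1}. They also leave open the case of the Prandtl--Reuss evolution. There, Theorem~\ref{thm:korn} would require spatial derivatives of the stress \emph{rate}.
\end{remark}

\section{Appendix}\label{sec:appendix}
\subsection{The quantitative Fenchel inequality}
\begin{proof}[Proof of Lemma~\ref{lem:gap}]
We write $\mathsf{N}:=\mathsf{N}(\zeta,\sigma)$, $\mathsf{P}:=\mathsf{P}(\xi)$ and
\begin{align*}
\mathsf{D}:=f(\xi)+f^{*}(\sigma)-\langle\sigma,\xi\rangle=f(\xi)-f(\zeta)-\langle\sigma,\xi-\zeta\rangle.
\end{align*}

\emph{Case} (L). On the closed unit ball we have $H_{a}^{*}=\frac a2|\cdot|^{2}$. By \eqref{eq:Ndef} and the convexity of $f_{1}$,
\begin{align*}
\mathsf{D}\geq\ell\big(H_{a}(\xi)+\tfrac a2|\mathsf{N}|^{2}-\langle\mathsf{N},\xi\rangle\big).
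\end{align*}
If $|\xi|\leq a$, the bracket equals $\frac a2|\mathsf{P}-\mathsf{N}|^{2}$. If $|\xi|>a$, it equals
\begin{align*}
(|\xi|-a)(1-\langle\mathsf{N},\mathsf{P}\rangle)+\tfrac a2|\mathsf{P}-\mathsf{N}|^{2}\geq\tfrac12|\xi|\,|\mathsf{P}-\mathsf{N}|^{2},
\end{align*}
because $|\mathsf{N}|\leq1=|\mathsf{P}|$. Thus $\mathsf{D}\geq\frac{\ell}{2}\mathsf{m}(\xi)|\mathsf{P}-\mathsf{N}|^{2}$.

For the second term in (a), we may assume $\xi\neq0$. Let $L$ be the Lipschitz constant of $f$, and put
\begin{align*}
\Sigma:=f'(\xi),\qquad\theta:=\min\Big\{\frac{1}{4L},\frac{1}{2\Lambda}\Big\},\qquad\widehat{\xi}:=\xi+\theta|\xi|(\sigma-\Sigma).
\end{align*}
Then $|\widehat{\xi}-\xi|\leq|\xi|/2$. By \eqref{eq:T2}, $f'$ is $(2\Lambda/|\xi|)$-Lipschitz on the closed ball of radius $|\xi|/2$ about $\xi$. Since $f^{*}(\sigma)\geq\langle\sigma,\widehat{\xi}\rangle-f(\widehat{\xi})$, Taylor's formula gives
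\begin{align*}
\mathsf{D}\geq f(\xi)-f(\widehat{\xi})+\langle\sigma,\widehat{\xi}-\xi\rangle\geq(\theta-\Lambda\theta^{2})|\xi|\,|\sigma-\Sigma|^{2}\geq\tfrac{\theta}{2}|\xi|\,|\sigma-\Sigma|^{2}.
\end{align*}
As $\mathsf{e}=0$, this proves (a). For (b), we apply (a) to $j\xi$ and divide by $j$. We then let $j\to\infty$ along a subsequence for which $f'(j\xi)$ converges.

\emph{Cases} (H) \emph{and} (R). Choose $\widehat{\sigma}\in\partial f(\xi)$ and put $\Sigma:=\widehat{\sigma}^{D}$. Then $\mathsf{e}(\xi)=\A\widehat{\sigma}$ and $\mathsf{e}(\zeta)=\A\sigma$. The matrix $p:=\xi-\A\widehat{\sigma}$ is trace-free and lies in the normal cone of $K$ at $\Sigma$. Thus either $p=0$, or $\Sigma\in\partial K$ and $\mathsf{P}=\mathbf{n}(\Sigma)$. From $f(\xi)=\langle\widehat{\sigma},\xi\rangle-\frac12\langle\A\widehat{\sigma},\widehat{\sigma}\rangle$ we obtain
\begin{align*}
\mathsf{D}=\langle\Sigma-\sigma^{D},p\rangle+\tfrac12\langle\A(\widehat{\sigma}-\sigma),\widehat{\sigma}-\sigma\rangle.
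\end{align*}
The second summand controls $|\mathsf{e}(\xi)-\mathsf{e}(\zeta)|^{2}$. Since $\partial K$ is positively curved, $K$ is contained in a ball of fixed radius which touches it at any prescribed boundary point. Hence the first summand is at least $c|p|\,|\Sigma-\sigma^{D}|^{2}$. As $\mathbf{n}$ is Lipschitz, this in turn controls $|p|\,|\mathsf{P}-\mathsf{N}|^{2}$, and (a) follows. Finally, $f^{\infty}$ is the integrand of case (R), so that (b) is the same computation with $\A=0$.
\end{proof}

\subsection{The weak type estimates}
We use the following facts from \cite{Stein}. Second order Riesz transforms are of weak type $(1,1)$ and bounded on $\lebe^{p}$ for $1<p<\infty$. Convolution with $|x|^{1-n}$ maps $\lebe^{1}(\R^{n})$ to weak $\lebe^{q}(\R^{n})$.

\begin{proof}[Proof of Lemma~\ref{lem:CZ}]
Rotations of the $(x_{1},x_{2})$-plane preserve $\omega$, and we may replace $(g,Z)$ by $(-g,-Z)$. We can therefore assume that $Z=\operatorname{diag}(z_{1},z_{2})$ with $\kappa^{2}\leq z_{1},z_{2}\leq3$. By \eqref{eq:compat}, the field $G=\sg(V)'$ satisfies
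\begin{align*}
(z_{2}\partial_{1}^{2}+z_{1}\partial_{2}^{2})\omega(V)=\partial_{1}\partial_{2}(z_{2}G_{11}-z_{1}G_{22})+(z_{1}\partial_{2}^{2}-z_{2}\partial_{1}^{2})G_{12}.
\end{align*}
The right-hand side does not change if $gZ$ is subtracted from $G$.

In the variables $y_{1}=x_{1}/\sqrt{z_{2}}$ and $y_{2}=x_{2}/\sqrt{z_{1}}$, the operator on the left is the planar Laplacian $\Delta_{y}$. With $\mathsf{R}_{ij}:=\partial_{y_{i}}\partial_{y_{j}}\Delta_{y}^{-1}$, we may thus take
\begin{align*}
\mathcal{T}_{Z}G:=\mathsf{R}_{12}\big(\sqrt{z_{2}/z_{1}}\,G_{11}-\sqrt{z_{1}/z_{2}}\,G_{22}\big)+(\mathsf{R}_{22}-\mathsf{R}_{11})G_{12},
\end{align*}
acting on each plane $(x_{3},\dots,x_{n})=\mathrm{const}$. The coefficients are at most $\sqrt3/\kappa$. A linear change of variables affects neither the weak $(1,1)$ norm nor the $\lebe^{q}$-norm of an operator. The asserted bounds therefore hold on each plane, and on $\R^{n}$ by Fubini's theorem.
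\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:necas}]
Let $L:=\operatorname{diag}(1,1,b,\dots,b)$, and put
\begin{align*}
\widetilde{W}(y):=W(Ly),\qquad\widetilde{M}(y):=LM(Ly),\qquad\widetilde{g}(y):=Lg(Ly).
\end{align*}
Only $\partial_{1}$ and $\partial_{2}$ occur in $\di M$, and so $\nabla\widetilde{W}+\di\widetilde{M}=\widetilde{g}$. Moreover, $|\widetilde{M}_{kj}|\leq\Xi\circ L$ and $|\widetilde{g}|\leq|g|\circ L$. Since $\widetilde{W}$ has compact support,
\begin{align*}
\widetilde{W}=-\Delta^{-1}\di\di\widetilde{M}+\Delta^{-1}\di\widetilde{g}.
\end{align*}
The two weak type bounds quoted above give
\begin{align*}
\frac{|\{|W|>\tau\}|}{\det L}=|\{|\widetilde{W}|>\tau\}|\lesssim\frac{\|\Xi\|_{\lebe^{1}}}{\tau\det L}+\Big(\frac{\|g\|_{\lebe^{1}}}{\tau\det L}\Big)^{q}.
\end{align*}
It remains to note that $(\det L)^{1-q}=b^{-\frac{n-2}{n-1}}\leq1/b$.
\end{proof}

\end{document}
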